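\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\renewcommand{\thepart}{\Roman{part}}
\setlist[enumerate]{label=\textup{(\roman*)}}

\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\length}{length}
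\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\size}{size}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fy}{\mathfrak{y}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Af}{\mathbf{A}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\cL}{\mathcal{L}}

\begin{document}
\title{Uniform bounds on powers of ideals and the height theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $I$ be an ideal in a regular ring that contains a field or is unramified,
and let $h$ be the largest height of a minimal prime of $I$. We prove that
$R/I^n$ has a filtration of length $O(n^h)$ whose factors are quotients of
$R/I$. For these rings, this settles a conjecture of Jiang and strengthens
Serre's height theorem to an inequality of lengths that is uniform over all
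modules. We also prove a common generalization of the New Intersection Theorem
and of the theorem on symbolic powers due to Ein--Lazarsfeld--Smith,
Hochster--Huneke, Ma--Schwede, and Murayama. It implies that every
quasi-excellent ring of finite dimension, reduced or not, has a constant $c$
such that $I^{(cn)} \subseteq I^n$ for all ideals $I$ of finite projective
dimension and all $n$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Fix a proper ideal $I$ in a Noetherian ring $R$. Its \textsl{symbolic powers}
are
\[
  I^{(n)} \coloneqq \bigcap_{\fp \in \Ass(R/I)} I^nR_\fp \cap R .
\]
Thus $I^{(n)}$ is determined at the associated primes of $I$, whereas $I^n$
usually has further components of larger height.

In a regular ring, these further components have a limited effect. Following
work of Swanson \cite{Swa00}, it was shown that
\begin{equation}\label{eq:els}
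  I^{(hn)} \subseteq I^n
\end{equation}
whenever $h \ge 1$ bounds the analytic spreads of $I$ at its associated primes.
This is due to Ein, Lazarsfeld, and Smith \cite{ELS01} and Hochster and Huneke
\cite{HH02} in equal characteristic, to Ma and Schwede \cite{MS18} for radical
ideals in excellent rings of mixed characteristic, and to Murayama
\cite[Theorem A]{Mur21} in general.

One can ask whether the height also controls how many copies of $R/I$ are
needed to build $R/I^n$. Hochster and Huneke \cite{HH09} defined the
\textsl{quasilength} $\cL_I(M)$ of a module $M$ to be the least length of a
filtration of $M$ whose factors are quotients of $R/I$. Jiang \cite{Jia26}
defined
\[
  \size(I) \coloneqq \inf\bigl\{ s \ge 0 \bigm| \cL_I(R/I^n) = O(n^s) \bigr\}
\]
and showed that it lies between the superheight and the arithmetic rank of $I$.
Jiang conjectured that $\size(\fp) = \height(\fp)$ for every prime $\fp$ of a
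regular local ring \cite[Conjecture 4.2]{Jia26}, and deduced the case
$\dim(R/\fp) = 1$ from a linear containment such as \eqref{eq:els}
\cite[Theorem 3.16]{Jia26}. The conjecture remained open for primes of height
two in dimension four.

\subsection{Main theorem}
We call a regular ring $R$ \textsl{unramified} if each local ring $R_\fm$
either contains a field or has residue characteristic
$p \notin \fm^2R_\fm$. We prove Jiang's conjecture for these rings. The ring
need not be local, and the ideal need not be prime.

\begin{alphthm}\label{thm:A}
Let $R$ be an unramified regular ring, let $I \subsetneq R$ be an ideal, and
let $h$ be the largest height of a minimal prime of $I$. Then there is a
constant $C$ such that
\[
  \cL_I(R/I^n) \le Cn^h
\]
for all $n \ge 1$. In particular, $\size(I) = h$.
\end{alphthm}

The exponent is optimal, as one sees by localizing at a minimal prime. By
comparison, the exponent obtained by refining the $I$-adic filtration of a
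local ring is the analytic spread of $I$, which can equal $\dim(R)$.

Tensoring the filtration in Theorem \ref{thm:A} with a module gives a bound
that is independent of the module. For every $R$-algebra $S$ and every
$S$-module $N$, we have
\begin{equation}\label{eq:length}
  \length_S(N/I^nN) \le Cn^h \cdot \length_S(N/IN).
\end{equation}
If $N = S$ is a Noetherian local ring and $IS$ is primary to its maximal ideal,
then \eqref{eq:length} yields $\dim(S) \le h$, which is Serre's height theorem
\cite[Chapter V]{Ser65}.

For prime ideals in power series rings, $C$ can be chosen to depend only on the
height and the multiplicity (Proposition \ref{prop:mult}). Theorem \ref{thm:A}
also shows that the $2 \times 2$ minors of a generic $2 \times 3$ matrix
generate an ideal of size $2$ over every field, which answers
\cite[Question 4.5]{Jia26}. An answer to that question and results on the size
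of intersections have been announced for the forthcoming paper \cite{HJ27},
which we have not seen.

\subsection{Containments in singular rings}
The containment \eqref{eq:els} is related to a different height theorem, the
New Intersection Theorem \cite{PS73,Rob87}. We first state an application of
this relation, in which the regularity of the ring is replaced by a homological
condition on the ideal.

\begin{alphthm}\label{thm:B}
Let $R$ be a Noetherian ring.
\begin{enumerate}
  \item Let $I$ be an ideal of finite projective dimension, and let $h \ge 1$
    bound the analytic spread of $IR_\fp$ for all $\fp \in \Ass(R/I)$. Then
    $I^{(hn)} \subseteq \overline{I^n}$ for all $n \ge 1$.
  \item Suppose that $R$ is local, or is quasi-excellent of finite dimension.
    Then there is an integer $c$, depending only on $R$, such that
    \[
      I^{(cn)} \subseteq I^n
    \]
    for all ideals $I$ of finite projective dimension and all $n \ge 1$.
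\end{enumerate}
\end{alphthm}

In equal characteristic, (i) follows from a tight closure containment of
Hochster and Huneke \cite{HH02}. Grifo, Ma, and Schwede \cite{GMS19} obtained
sharper exponents when $R$ is $F$-finite Gorenstein and $R/I$ is $F$-pure.
Uniform containments for ideals of infinite projective dimension are known for
several classes of domains, including isolated, strongly $F$-regular, and klt
singularities \cite{HKV09,Pol24,LP26}. Statement (ii) makes no assumption on
the singularities of $R$, so some assumption on $I$ is necessary. For example,
the prime $(x)$ of $k[[x,y]]/(xy)$ equals all of its symbolic powers.

For the general statement, let $F$ be a bounded complex of finitely generated
projective modules with $F_i = 0$ for $i < 0$. We say that $I$
\textsl{annihilates} $F$ if multiplication by each element of $I$ is
null-homotopic on $F$. We set
\[
  \pd_\fp(F) \coloneqq \sup\bigl\{ i \bigm| H_i(F \otimes_R \kappa(\fp)) \ne 0
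  \bigr\}, \qquad
  \Sigma(F) \coloneqq \bigl\{ \fp \in \Spec(R) \bigm| \pd_\fp(F) \ge
  \height(\fp) \bigr\}.
\]

\begin{alphthm}\label{thm:C}
Let $R$ be a universally catenary Noetherian domain, and let $F$ be as above.
Let $I$ and $J$ be ideals such that $I$ annihilates $F$ and $H_0(F)$ surjects
onto $R/J$. Choose integers $h \ge 1$ and $e \ge 0$ such that for all
$\fp \in \Sigma(F)$, the analytic spread of $IR_\fp$ is at most $h$ and
$\pd_\fp(F) \le \height(\fp) + e$. Then
\begin{equation}\label{eq:C}
  \bigl\{ u \in R \bigm| u \in I^{(e+1)hn}R_\fp \text{ for all }
  \fp \in \Sigma(F) \bigr\} \subseteq \overline{J^n}
\end{equation}
for all $n \ge 1$. If $R$ is regular, then $\overline{J^n}$ can be replaced by
$J^n$.
\end{alphthm}

If $R$ is regular and $F$ resolves $R/I$, then $\Sigma(F) = \Ass(R/I)$ and we
can take $e = 0$, by the Auslander--Buchsbaum formula. This recovers
\eqref{eq:els} with the same exponent.

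At the other extreme, let $(R,\fm)$ be a complete local domain, and let $F$ be
a minimal complex with $F_0 \ne 0$ and homology of finite length. If $F$ had
length less than $\dim(R)$, then $\Sigma(F)$ would be empty, and \eqref{eq:C}
with $J = \fm$ would give $R \subseteq \fm$. This recovers the New Intersection
Theorem. The intermediate cases include a uniform form of the Eagon--Northcott
bound for ideals of minors (Corollary \ref{cor:det}).

\begin{remark}\label{rem:ramified}
We do not prove Jiang's conjecture for ramified regular rings. A complete
ramified regular local ring is the quotient of an unramified one by a single
element, so Theorem \ref{thm:A} and Lemma \ref{lem:G}(i) give only
$h \le \size(I) \le h+1$ in that case. We also do not know whether the constant
in Theorem \ref{thm:A} can be chosen independently of $I$ for radical ideals
$I$.
\end{remark}

\subsection{Discussion of proof strategies}
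\subsubsection{Filtrations via finite covers}
Theorem \ref{thm:A} is clear for an ideal with $h$ generators. A subvariety $X$
of codimension $h$ is in general not defined by $h$ equations, even locally.
However, its preimage in a suitable finite cover is a \emph{union} of closed
sets that are locally defined by $h$ equations. To construct the cover, we
choose a smooth projection of relative dimension $h$ that is quasi-finite on
$X$, and extend the base until $X$ becomes a union of sections. A bound
$O(n^h)$ passes to finite unions, and it descends from the cover by the direct
summand theorem.

Turning a subvariety into a section by base change is familiar from Serre's
reduction to the diagonal \cite{Ser65} and Quillen's proof of Gersten's
conjecture \cite{Qui73}. For Proposition \ref{prop:mult} we use Chow equations,
as Koll\'ar does in \cite{Kol99}.

\subsubsection{Containments via big Cohen--Macaulay algebras}
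The proof of Theorem \ref{thm:C} begins with Murayama's method
\cite[\S4]{Mur21}. We adjoin a root $v$ of the element $u$ and apply the
Brian\c{c}on--Skoda theorem in a big Cohen--Macaulay algebra $B$. Murayama
concludes by using the flatness of $B$ over $R$, which fails for singular
rings. Instead, we show that $H_0(F \otimes_R B)$ embeds in the hypercohomology
of an open set on which $v$ kills the homology of $F \otimes_R B$. An
annihilator argument in the style of Roberts \cite{Rob76} then shows that
$v^{e+1}$ kills $H_0(F \otimes_R B)$.

\subsection{Outline}
Section \ref{sect:prelim} lists the results that we quote. In Part
\ref{part:I}, we establish permanence properties for the growth of quasilength
(\S\ref{sect:growth}) and prove Theorem \ref{thm:A} (\S\ref{sect:A}). In Part
\ref{part:II}, we study perfect complexes over big Cohen--Macaulay algebras
(\S\ref{sect:bcm}) and prove Theorems \ref{thm:B} and \ref{thm:C}
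(\S\ref{sect:BC}). The two parts are independent.

\subsection*{Conventions}
Rings are commutative and unital, and regular rings are Noetherian. Complexes
are indexed homologically. A bar over an ideal denotes its integral closure.

\section{Preliminaries}\label{sect:prelim}
\subsection{Quasilength}
The following facts come directly from the definition; see
\cite[Proposition 1.1]{HH09} and \cite[Lemma 3.4]{Jia26}. Quasilength is
subadditive on short exact sequences and does not increase when we pass to a
quotient. For an $R$-algebra $S$ and an ideal $J$, we have
\begin{equation}\label{eq:ql}
  \cL_{IS}(M \otimes_R S) \le \cL_I(M), \qquad
  \cL_I(M) \le \cL_I(R/J) \cdot \cL_J(M).
\end{equation}

\subsection{Regular rings}
\begin{theorem}[{\cite{Hoc73,And18}}]\label{thm:dsc}
Every module-finite extension $S \subseteq S'$ of a regular ring $S$ splits as
a map of $S$-modules.
\end{theorem}

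An unramified regular local ring is flat with geometrically regular fibers over
$\ZZ$ or over some $\FF_p$. Popescu's theorem therefore gives the following.

\begin{theorem}[{\cite{Pop86}; \cite[Tag 07GC]{Stacks}}]\label{thm:pop}
Every unramified regular local ring is a filtered colimit of smooth
$\ZZ$-algebras or of smooth $\FF_p$-algebras.
\end{theorem}

\subsection{Integral closure and uniformity}
Membership in $\overline{\fa}$ can be tested locally, modulo the minimal
primes, and after a faithfully flat or an integral extension
\cite[\S\S1.1, 1.6]{SH06}. We also need the uniform Artin--Rees and
Brian\c{c}on--Skoda theorems of Ma, McDonald, R.G., and Schwede.

\begin{theorem}[{\cite{MMRS25}}]\label{thm:unif}
Let $R$ be a quasi-excellent ring of finite dimension.
\begin{enumerate}
  \item For finitely generated modules $M' \subseteq M$, there is an integer
    $k \ge 0$ such that $\fa^{n+k}M \cap M' \subseteq \fa^nM'$ for all ideals
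    $\fa$ and all $n \ge 0$.
  \item If $R$ is reduced, there is an integer $k \ge 0$ such that
    $\overline{\fa^{n+k}} \subseteq \fa^n$ for all ideals $\fa$ and all
    $n \ge 0$.
\end{enumerate}
\end{theorem}

\subsection{Big Cohen--Macaulay algebras}
An algebra $B$ over a Noetherian local ring $(R,\fm)$ is \textsl{big
Cohen--Macaulay} if $\fm B \ne B$ and every system of parameters of $R$ is a
regular sequence on $B$. If $R$ is regular, such an algebra is faithfully flat
\cite[Lemma 2.1]{HH95}.

\begin{theorem}\label{thm:bcm}
Let $R$ be a complete local domain with algebraically closed residue field.
Then there is a big Cohen--Macaulay $R$-algebra $B$ such that
$\overline{\fa^h} \subseteq \fa B$ for every $h \ge 1$ and every ideal
$\fa \subseteq R$ generated by $h$ elements.
\end{theorem}

This is \cite[Theorem 7.1]{HH95} in characteristic $p$ and
\cite[Theorem 7.14]{AS07} in equal characteristic zero. In mixed
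characteristic, it is the combination of \cite[Theorem 4.2]{Hei01},
\cite[Theorem 4.8]{Jia21}, and \cite[Proposition 4.1]{RG18}. See
\cite[\S3 and Table 1]{Mur21} for all three cases.

\part{Filtrations via finite covers}\label{part:I}
\section{Growth of quasilength}\label{sect:growth}
\begin{definition}
Let $h \ge 0$ be an integer. An ideal $I$ in a Noetherian ring $R$
\textsl{satisfies $(G_h)$} if there is a constant $C$ such that
$\cL_I(R/I^n) \le Cn^h$ for all $n \ge 1$.
\end{definition}

The unit ideal satisfies $(G_0)$, and $(G_h)$ implies $(G_{h+1})$.

\begin{lemma}\label{lem:G}
Let $I$ and $J$ be ideals in a Noetherian ring $R$.
\begin{enumerate}
  \item The condition $(G_h)$ depends only on $\sqrt{I}$, and it passes from
    $I$ to $IS$ for every Noetherian $R$-algebra $S$.
  \item An ideal generated by $h$ elements satisfies $(G_h)$.
  \item If $f \in I$ and the ideal $I/fR$ of $R/fR$ satisfies $(G_{h-1})$, then
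    $I$ satisfies $(G_h)$.
  \item If $I$ and $J$ satisfy $(G_h)$, then so does $IJ$.
  \item If $s_1,\dots,s_k$ generate the unit ideal and each $IR_{s_j}$
    satisfies $(G_h)$, then so does $I$.
  \item Let $R \to R'$ be module-finite and split as a map of $R$-modules. If
    $IR'$ satisfies $(G_h)$, then so does $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that $I^a \subseteq J$ and $J^a \subseteq I$. Then $\cL_I(R/J)$ is
finite, and \eqref{eq:ql} gives
$\cL_I(R/I^n) \le \cL_I(R/J) \cdot \cL_J(R/J^{an})$. The second claim also
follows from \eqref{eq:ql}.

(ii) There are at most $n^h$ monomials of degree less than $n$ in the
generators. Adjoining them one at a time, in order of decreasing degree, gives
a filtration of $R/I^n$ with cyclic factors killed by $I$.

(iii) Set $M = R/I^n$. Then $f^nM = 0$, and each $f^iM/f^{i+1}M$ is a quotient
of $R/(I^n + fR)$.

(iv) Write $I = (f_1,\dots,f_r)$ with $r \ge 1$, and set
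$I^{[n]} = (f_1^n,\dots,f_r^n)$. We have
$I^{rn} \subseteq I^{[n]} \subseteq I^n$. In the exact sequence
\[
  0 \longrightarrow I^{[n]}/I^{[n]}J^n \longrightarrow R/I^{[n]}J^n
  \longrightarrow R/I^{[n]} \longrightarrow 0,
\]
the first term is a quotient of $(R/J^n)^{\oplus r}$, the last term is a
quotient of $R/I^{rn}$, and the middle term surjects onto $R/(IJ)^n$. A module
killed by $I$ or by $J$ is killed by $IJ$. Hence
\[
  \cL_{IJ}\bigl(R/(IJ)^n\bigr) \le r\,\cL_J(R/J^n) + \cL_I(R/I^{rn}).
\]

(v) Set $M = R/I^n$, fix $s = s_j$, and let $L_j = \cL_{IR_s}(M_s)$. There are
elements $m_1,\dots,m_{L_j} \in M$ that generate $M_s$, and an integer $a$, such
that
\[
  s^aIm_i \subseteq Rm_1 + \dots + Rm_{i-1}
\]
in $M$ for all $i$. The elements $m_i' = s^{ai}m_i$ satisfy
$Im_i' \subseteq Rm_1' + \dots + Rm_{i-1}'$. They therefore generate a
submodule $M_j \subseteq M$ with $\cL_I(M_j) \le L_j$ and $(M_j)_s = M_s$. The
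map $\bigoplus_j M_j \to M$ is surjective, so $\cL_I(M) \le \sum_j L_j$.

(vi) A retraction $R' \to R$ induces a surjection $R'/I^nR' \to R/I^n$. If $R'$
is generated by $\mu$ elements as an $R$-module, then every quotient of
$R'/IR'$ has $I$-quasilength at most $\mu$ over $R$. Thus
$\cL_I(R/I^n) \le \mu\,\cL_{IR'}(R'/I^nR')$.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sect:A}
\subsection{Splitting a subvariety into sections}
\begin{proposition}\label{prop:sections}
Let $S$ be a polynomial ring in finitely many variables over $\ZZ$ or $\FF_p$.
Let $R$ be a smooth $S$-algebra of relative dimension $h$, and let
$\fp \subseteq R$ be a prime such that $S \to R/\fp$ is injective and
quasi-finite. Then $\fp$ satisfies $(G_h)$.
\end{proposition}

\begin{proof}
Write $T = \Spec(S)$, $Y = \Spec(R)$, and $X = \Spec(R/\fp)$. By Zariski's main
theorem \cite[Tag 00QB]{Stacks}, there is a subring $A \subseteq R/\fp$,
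module-finite over $S$, such that $X$ is an open subscheme of
$X^* = \Spec(A)$.

Let $L$ be a finite normal field extension of $\Frac(S)$ that contains
$\Frac(A)$, and let $S'$ be the integral closure of $S$ in $L$. Then $S'$
contains $A$, and $S'$ is module-finite over $S$ because $S$ is excellent. Set
\[
  T' = \Spec(S'), \qquad R' = R \otimes_S S', \qquad Y' = \Spec(R').
\]
Each $g$ in the finite group $G = \Aut(L/\Frac(S))$ restricts to a map
$A \to S'$. Let $\sigma_g\colon T' \to X^*$ be the corresponding $T$-morphism,
and let $\Gamma_g \subseteq X^* \times_T T'$ be its graph, which is a closed
subscheme.

We claim that the $\Gamma_g$ cover $X^* \times_T T'$. A point of this product
is represented by ring maps $\alpha\colon A \to \Omega$ and
$\beta\colon S' \to \Omega$ that agree on $S$, where $\Omega$ is an
algebraically closed field. As $S'$ is integral over $A$, the map $\alpha$
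extends to $\alpha'\colon S' \to \Omega$. Since $S$ is integrally closed and
$L/\Frac(S)$ is normal, two maps from $S'$ to a field that agree on $S$ differ
by an element of $G$ \cite[Chapter V, \S2, no.\ 3, Proposition 6 and Corollary
1]{Bou72}. Hence $\alpha' = \beta \circ g$ for some $g$, and the point lies on
$\Gamma_g$.

It follows that $V(\fp R') = X \times_T T'$ is, as a set, the union of the
subschemes
\[
  Z_g = \Gamma_g \cap (X \times_T T').
\]
Each $Z_g$ is closed in $X \times_T T'$, and hence in $Y'$. Let
$\fa_g \subseteq R'$ be its ideal. The scheme $Z_g$ is the image of a section
of the smooth morphism $Y' \to T'$ over the open set $\sigma_g^{-1}(X)$.
Therefore $\fa_g$ is generated by $h$ elements near each point of $Z_g$
\cite[Tag 067R]{Stacks}, and it is the unit ideal elsewhere.

By Lemma \ref{lem:G}(ii) and (v), each $\fa_g$ satisfies $(G_h)$. By (iv) and
(i), so do $\prod_g \fa_g$ and $\fp R'$. Finally, $S \to S'$ splits by Theorem
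\ref{thm:dsc}. Hence $R \to R'$ splits, and (vi) applies.
\end{proof}

\subsection{Smooth algebras}
\begin{proposition}\label{prop:smooth}
Let $R$ be a smooth algebra over $V$, where $V = \ZZ$ or $V = \FF_p$. Then
every prime $\fp \subseteq R$ of height $h$ satisfies $(G_h)$.
\end{proposition}

\begin{proof}
If $V = \ZZ$ and $\fp$ contains a prime number $p$, then $\fp/pR$ has height
$h-1$ in the smooth $\FF_p$-algebra $R/pR$. By Lemma \ref{lem:G}(iii), it
therefore suffices to treat the case $\fp \cap V = 0$.

Set $Y = \Spec(R)$ and $X = V(\fp)$. By Lemma \ref{lem:G}(v), we may fix a
closed point $x \in X$ and shrink $Y$ around $x$. So we assume that $Y$ is
integral and \'etale over $\Af^N_V$. The generic fiber of $X$ over $V$ has
dimension $N-h$. Let $p$ be the residue characteristic of $x$. The fiber
$X_{\FF_p}$ also has dimension $N-h$. Indeed, when $V = \ZZ$, the minimal
primes of $\fp + pR$ have height $h+1$ in $R$ and height $h$ in $R/pR$.

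Let $X_0$ be the closure of the image of $X_{\FF_p}$ in $\Af^N_{\FF_p}$.
Nagata's proof of Noether normalization gives a sequence of substitutions
$t_i \mapsto t_i + t_j^a$ with $i \ne j$, after which the projection
$X_0 \to \Af^{N-h}_{\FF_p}$ is finite. These substitutions are defined over
$V$. We obtain a smooth morphism
\[
  Y \longrightarrow \Af^{N-h}_V
\]
of relative dimension $h$ whose restriction to $X$ is quasi-finite at $x$. The
quasi-finite locus is open, so after shrinking $Y$ this restriction is
quasi-finite. It is dominant, as the generic fibers over $V$ have the same
dimension. Now apply Proposition \ref{prop:sections}.
\end{proof}

\subsection{Unramified regular rings}
\begin{proof}[Proof of Theorem \ref{thm:A}]
By Lemma \ref{lem:G}(i) and (iv), the upper bound reduces to showing that a
prime $\fp$ of height $h$ satisfies $(G_h)$. By (v), it suffices to show this
near each maximal ideal $\fm \supseteq \fp$.

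Since $R_\fp$ is regular, we can choose generators $f_1,\dots,f_r$ of $\fp$ and
an element $w \notin \fp$ such that
\begin{equation}\label{eq:rels}
  wf_i \in (f_1,\dots,f_h) \qquad \text{for all } i.
\end{equation}
By Theorem \ref{thm:pop}, there is a map $R_0 \to R_\fm$ from a smooth algebra
over $\ZZ$ or $\FF_p$ such that $w$, the $f_i$, and the relations
\eqref{eq:rels} lift to $R_0$. Let $\fq \subseteq R_0$ be the contraction of
$\fp R_\fm$, and let $\fp_0 \subseteq \fq$ be a minimal prime of
$(f_1,\dots,f_r)R_0$. As $w \notin \fp_0$, the prime $\fp_0$ is minimal over
$(f_1,\dots,f_h)R_0$, so it has height at most $h$. By Proposition
\ref{prop:smooth}, it satisfies $(G_h)$.

We have $\fp_0R_\fm = \fp R_\fm$ by construction. Since $R_0$ is finitely
presented over $\ZZ$, there is an element $s \notin \fm$ such that
$R_0 \to R_\fm$ factors through $R_s$ and $\fp_0R_s = \fp R_s$. Thus $\fp R_s$
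satisfies $(G_h)$ by Lemma \ref{lem:G}(i). This proves the upper bound.

Finally, let $\fp$ be a minimal prime of $I$ of height $h$. Then
\[
  \length(R_\fp/I^nR_\fp) \le \cL_I(R/I^n) \cdot \length(R_\fp/IR_\fp),
\]
and the left-hand side is eventually a polynomial in $n$ of degree $h$. Hence
$\size(I) = h$.
\end{proof}

\subsection{Dependence of the constant on the ideal}
The next bound does not involve the dimension of the ring.

\begin{proposition}\label{prop:mult}
For all $h,m \ge 1$, there is a constant $C(h,m)$ with the following property.
Let $R = k[[x_1,\dots,x_d]]$, where $k$ is an infinite field, and let $\fp$ be
a prime of height $h$ such that $R/\fp$ has multiplicity $m$. Then
$\cL_\fp(R/\fp^n) \le C(h,m)\,n^h$ for all $n \ge 1$.
\end{proposition}

\begin{proof}
After a general linear change of coordinates, $R/\fp$ is module-finite of rank
$m$ over $S = k[[x_{h+1},\dots,x_d]]$. Let $\sigma_1,\dots,\sigma_m$ be the
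$S$-embeddings of $R/\fp$ in an algebraic closure of $\Frac(S)$, each repeated
according to the inseparable degree. Set
\[
  S' = S\bigl[\sigma_j(x_i) : 1 \le i \le h,\ 1 \le j \le m\bigr], \qquad
  R' = R \otimes_S S' = S'[[x_1,\dots,x_h]].
\]
Then $R'$ is generated by at most $m^{hm}$ elements as an $R$-module, and
$R \to R'$ splits by Theorem \ref{thm:dsc}. Put
$\delta_{ij} = x_i - \sigma_j(x_i)$ and
$\fa_j = (\delta_{1j},\dots,\delta_{hj})R'$. The ideal $\fa_j$ is the kernel of
the $S'$-algebra map $R' \to S'$ induced by $\sigma_j$, so it contains $\fp$.

For indeterminates $t_1,\dots,t_h$, the polynomial
\[
  \Phi = \prod_{j=1}^m (t_1\delta_{1j} + \dots + t_h\delta_{hj})
\]
is the value at $\sum_i t_ix_i$ of the characteristic polynomial of the image
of $\sum_i t_ix_i$ in $(R/\fp)[t]$. As $S$ is normal, that characteristic
polynomial has coefficients in $S[t]$. By the Cayley--Hamilton theorem, the
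coefficients of $\Phi$ lie in $\fp$.

Now regard the $\delta_{ij}$ as indeterminates over $\ZZ$. A prime that
contains all coefficients of $\Phi$ contains $\delta_{1j},\dots,\delta_{hj}$
for some $j$. Specializing back to $R'$, we find an integer $a = a(h,m)$ with
$(\fa_1 \cdots \fa_m)^a \subseteq \fp R'$. In the notation of the proof of
Lemma \ref{lem:G}(iv), it follows that
\[
  \fa_1^{[an]} \cdots \fa_m^{[an]} \subseteq \fp^nR'.
\]
Filter the quotient of $R'$ by the left-hand side using the partial products.
The $j$-th factor is a quotient of $h^{j-1}$ copies of $R'/\fa_j^{[an]}$, and
this module has $\fa_j$-quasilength at most $(an)^h$. The proof of Lemma
\ref{lem:G}(vi) now shows that $C(h,m) = m^{hm+1}h^ma^h$ works.
\end{proof}

\part{Containments via big Cohen--Macaulay algebras}\label{part:II}
\section{Perfect complexes over big Cohen--Macaulay algebras}\label{sect:bcm}
In this section, $R$ is a complete local domain, $B$ is a big Cohen--Macaulay
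$R$-algebra, and $F$ is a bounded complex of finite free $R$-modules in
non-negative degrees. We start with a form of the acyclicity lemma of Peskine
and Szpiro \cite{PS73}.

\begin{lemma}\label{lem:acyclic}
Let $K \subseteq R$ be an ideal, and let $a$ be an integer such that
$\pd_\fp(F) \le \height(\fp) + a$ for all primes $\fp \supseteq K$. Then
$H_i(\RG_K(F \otimes_R B)) = 0$ for all $i > a$.
\end{lemma}

\begin{proof}
The complex $E = \RG_K(F \otimes_R B)$ is bounded, and we may assume that it is
not exact. Let $i$ be the largest integer with $H_i(E) \ne 0$, and choose
$\fp \in \Ass_R(H_i(E))$. Then $\fp \supseteq K$, and the maximality of $i$
gives
\[
  H_i\bigl(F_\fp \otimes_{R_\fp} \RG_\fp(B)_\fp\bigr)
  \cong H_i(\RG_\fp(E))_\fp
  \cong \Gamma_\fp(H_i(E))_\fp \ne 0 .
\]
The prime $\fp$ contains $\height(\fp)$ elements that are part of a system of
parameters. These form a regular sequence on $B$, so the homology of
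$\RG_\fp(B)$ lies in degrees at most $-\height(\fp)$. The complex $F_\fp$ is
homotopy equivalent to a free complex in degrees at most $\pd_\fp(F)$.
Therefore $i \le \pd_\fp(F) - \height(\fp) \le a$.
\end{proof}

\begin{proposition}\label{prop:ann}
Suppose that $I$ annihilates $F$, and that $e \ge 0$ satisfies
$\pd_\fp(F) \le \height(\fp) + e$ for all $\fp \in \Sigma(F)$. Let $v \in B$ be
an element with $v \in IB_\fp$ for all $\fp \in \Sigma(F)$. Then
\[
  v^{e+1} \cdot H_0(F \otimes_R B) = 0.
\]
\end{proposition}

\begin{proof}
Set $E = F \otimes_R B$ and $K = \{ r \in R \mid rv \in IB \}$. Lemma
\ref{lem:acyclic}, applied to the zero ideal, shows that $H_j(E) = 0$ for
$j > e$. No prime in $\Sigma(F)$ contains $K$, so Lemma \ref{lem:acyclic} with
$a = -1$ shows that $H_0(\RG_K(E)) = 0$.

Choose generators $r_1,\dots,r_k$ of $K$. Let $\check{C}$ be the \v{C}ech
complex with terms
\[
  \check{C}^j = \bigoplus_{i_0 < \dots < i_j} R_{r_{i_0} \cdots r_{i_j}}
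  \qquad (j \ge 0),
\]
where $\check{C}^j$ is placed in homological degree $-j$. The exact triangle
$\RG_K(E) \to E \to \check{C} \otimes_R E$ gives a $B$-linear injection
\[
  H_0(E) \hookrightarrow H_0(\check{C} \otimes_R E).
\]
By the spectral sequence of the double complex, the target has a filtration by
$B$-submodules whose factors are subquotients of
$\check{C}^j \otimes_R H_j(E)$ for $0 \le j \le e$.

Since $I$ annihilates $F$, the ideal $IB$ kills every $H_j(E)$. Since
$r_iv \in IB$ for all $i$, the element $v$ kills every
$\check{C}^j \otimes_R H_j(E)$. Thus $v$ kills each of the $e+1$ factors, and
the result follows.
\end{proof}

\section{Proof of Theorems \ref{thm:B} and \ref{thm:C}}\label{sect:BC}
\subsection{Perfect complexes}
\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $u$ belong to the left-hand side of \eqref{eq:C}. We proceed in three
steps.

\smallskip\noindent\textbf{Step 1.} \emph{Let $R \to R'$ be a map of Noetherian
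rings such that
\begin{equation}\label{eq:ht}
  \height(\fq) \ge \height(\fq \cap R) \qquad \text{for all }
  \fq \in \Spec(R').
\end{equation}
Then the assumptions on $F$, $I$, $J$, $h$, $e$, and $u$ hold after base change
to $R'$.}

Let $\fq \in \Spec(R')$ and $\fp = \fq \cap R$. We have
$\pd_\fq(F \otimes_R R') = \pd_\fp(F)$. Hence $\Sigma(F \otimes_R R')$ maps into
$\Sigma(F)$, and the same $e$ works. The fiber cone of $IR'_\fq$ is a quotient
of a scalar extension of the fiber cone of $IR_\fp$, so the same $h$ works. The
remaining assumptions are clearly preserved.

\smallskip\noindent\textbf{Step 2.} \emph{We may assume that $R$ is a complete
local domain.}

It suffices to check that $u \in \overline{J^n}$ in each ring
$\widehat{R_\fm}/\fy$, where $\fm$ is a maximal ideal and $\fy$ is a minimal
prime of $\widehat{R_\fm}$. The ring $\widehat{R_\fm}$ is equidimensional by
Ratliff's theorem \cite[Theorem 31.7]{Mat89}. Thus for a prime
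$\fq \supseteq \fy$, we have
\[
  \height(\fq/\fy) = \height(\fq) \ge \height(\fq \cap R),
\]
and Step 1 applies. If $R$ is regular, then $\widehat{R_\fm}$ is a regular
domain, and membership in $J^n$ can also be checked in these rings.

\smallskip\noindent\textbf{Step 3.} \emph{The theorem holds for complete local
domains.}

Choose a complete regular local ring $A \subseteq R$ over which $R$ is
module-finite, taking $A = R$ if $R$ is regular. Choose a flat local map
$A \to A'$ such that $A'$ is a complete regular local ring with algebraically
closed residue field \cite[Chapitre IX, Appendice]{Bou83}. Then
$R \otimes_A A'$ is faithfully flat over $R$, and is module-finite and
torsion-free over $A'$.

Let $R_1$ be the quotient of $R \otimes_A A'$ by a minimal prime. Let
$R' = R_1[v]$, where $v$ is an element of an algebraic closure of $\Frac(R_1)$
with $v^{(e+1)n} = u$. The domain $R'$ is a module-finite extension of $A'$, so
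it is complete local with algebraically closed residue field. For
$\fq \in \Spec(R')$, going down gives
\[
  \height(\fq) = \height(\fq \cap A') \ge \height(\fq \cap A)
  = \height(\fq \cap R).
\]
Hence Step 1 applies to $R \to R'$.

Let $B$ be the $R'$-algebra from Theorem \ref{thm:bcm}, and let
$\fq \in \Sigma(F \otimes_R R')$. Since $v^{(e+1)n} \in I^{(e+1)hn}R'_\fq$, we
have $v \in \overline{I^hR'_\fq}$. The residue field of $R'_\fq$ is infinite,
so there is an ideal $\fa \subseteq IR'$ generated by $h$ elements such that
$\fa R'_\fq$ is a reduction of $IR'_\fq$ \cite[Proposition 8.3.7]{SH06}.
Therefore
\[
  v \in \overline{\fa^h}R'_\fq \subseteq \fa B_\fq \subseteq IB_\fq .
\]
By Proposition \ref{prop:ann}, the element $v^{e+1}$ kills
$H_0(F \otimes_R B)$. This module surjects onto $B/JB$, so $v^{e+1} \in JB$.
Taking $n$-th powers, we obtain $u \in J^nB$.

If $R$ is regular, then $B$ is big Cohen--Macaulay over $A'$, and hence is
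faithfully flat over $A'$ and over $R = A$. Thus $u \in J^n$.

In general, let $\omega$ be a canonical module of $R'$. The module
$\Hom_{R'}(B,\omega)$ is Matlis dual to the top local cohomology of $B$, which
is nonzero. As $\omega$ embeds in $R'$, there are an $R'$-linear map
$\theta\colon B \to R'$ and an element $b \in B$ with $\theta(b) \ne 0$. For
every $k \ge 1$, we have
\[
  \theta(b)\,u^k = \theta(bu^k) \in J^{nk}R'.
\]
Hence $u \in \overline{J^nR'}$ by \cite[Corollary 6.8.12]{SH06}, and so
$u \in \overline{J^nR_1}$. This holds for every choice of $R_1$, and faithfully
flat descent gives $u \in \overline{J^n}$.
\end{proof}

\begin{corollary}\label{cor:det}
Let $A$ be a Noetherian ring, and let $\fa \subsetneq A$ be an ideal with
$\pd_A(A/\fa) \le \ell$, where $\ell \ge 1$. Let $R$ be an $A$-algebra that is
a universally catenary Noetherian domain, and set $I = \fa R$. Then
\[
  \bigcap_{\height(\fp) \le \ell} I^{\ell^2n}R_\fp \cap R
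  \subseteq \overline{I^n}
\]
for all $n \ge 1$. If $R$ is regular, then $\overline{I^n}$ can be replaced by
$I^n$. In particular, this holds for the ideal of $t \times t$ minors of any
$a \times b$ matrix over $R$, where $1 \le t \le \min\{a,b\}$ and
$\ell = (a-t+1)(b-t+1)$.
\end{corollary}

\begin{proof}
We may assume that $I \ne 0$. Let $F$ be the base change to $R$ of a resolution
of $A/\fa$ of length at most $\ell$ by finitely generated projective modules.
Then $I$ annihilates $F$, and $H_0(F) = R/I$. The primes in $\Sigma(F)$ have
height between $1$ and $\ell$, so Theorem \ref{thm:C} applies with $h = \ell$
and $e = \ell - 1$. For the last statement, the generic determinantal ideal
over $\ZZ$ is perfect of grade $\ell$ by \cite{HE71}.
\end{proof}

\begin{remark}
The projective dimension in Corollary \ref{cor:det} cannot be replaced by the
height, even if $A$ is regular and $\ell^2$ is replaced by a larger constant.
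Let $A = k[x,y,z,w]$ with $k$ algebraically closed, and fix $N \ge 1$. Choose
pairwise disjoint lines in $\mathbf{P}^3$ that meet $V(x,y)$ and do not lie in
$V(x)$. Given finitely many such lines, the possible next lines sweep out a
dense set. We can therefore choose finitely many so that their ideal $\fa$
contains no nonzero form of degree at most $N$.

The ideal $\fa$ is radical of pure height two. Set $R = A/xA$ and $I = \fa R$.
Then $y \in IR_\fp$ for all primes $\fp$ of height at most two, so
$y^N \in I^NR_\fp$ for these primes. However, $y^N \notin \overline{I}$ for
degree reasons.
\end{remark}

\subsection{Ideals of finite projective dimension}
By prime avoidance, $u \in I^{(n)}$ if and only if $wu \in I^n$ for some $w$
that is a nonzerodivisor on $R/I$; see \cite[Lemma 2.1]{Mur21}.

\begin{lemma}\label{lem:modass}
Let $R$, $I$, and $h$ be as in Theorem \ref{thm:B}\textup{(i)}. Let
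$\fz \in \Ass(R)$, and let $w$ be a nonzerodivisor on $R/I$. If
$wu \in I^{hn} + \fz$, then the image of $u$ in $R/\fz$ lies in
$\overline{I^n(R/\fz)}$.
\end{lemma}

\begin{proof}
Let $T$ be the completion of $R$ at a maximal ideal containing $\fz$, and let
$\fy$ be a minimal prime of $\fz T$. It suffices to prove the claim in each of
the complete local domains $D = T/\fy$. By \cite[Theorem 23.2]{Mat89}, we have
$\fy \in \Ass(T)$.

Let $F$ be a finite resolution of $R/I$ by finitely generated projective
modules. Then $ID$ annihilates $F \otimes_R D$, and
$H_0(F \otimes_R D) = D/ID$. For a prime $\fq \supseteq \fy + IT$ of $T$, we
have
\begin{align*}
  \pd_{\fq/\fy}(F \otimes_R D)
  &= \depth(T_\fq) - \depth(T_\fq/IT_\fq)\\
  &\le \height(\fq/\fy) - \depth(T_\fq/IT_\fq).
\end{align*}
The equality is the Auslander--Buchsbaum formula. The inequality holds because
$\fy$ is an associated prime of $T$ \cite[Theorem 17.2]{Mat89}.

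We can therefore take $e = 0$ in Theorem \ref{thm:C}. Moreover, if $\fq/\fy$
lies in $\Sigma(F \otimes_R D)$, then $\fq \in \Ass(T/IT)$, and hence
$\fq \cap R \in \Ass(R/I)$. For such $\fq$, we have $w \notin \fq$, and the
analytic spread of $ID_\fq$ is at most $h$. Theorem \ref{thm:C} now gives
$u \in \overline{I^nD}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Statement (i) follows by applying Lemma \ref{lem:modass} to the minimal primes
of $R$.

For (ii), the local case reduces to the complete case by faithful flatness. We
therefore assume that $R$ is quasi-excellent of finite dimension. Call a
finitely generated module $M$ \textsl{good} if there is an integer $c \ge 1$
such that
\[
  wx \in I^{cn}M \quad \Longrightarrow \quad x \in I^nM
\]
for all ideals $I$ of finite projective dimension, all nonzerodivisors $w$ on
$R/I$, all $x \in M$, and all $n \ge 1$. We must show that $R$ is good.

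For $\fz \in \Ass(R)$, the module $R/\fz$ is good. This follows from Lemma
\ref{lem:modass} with $h = \max\{1,\dim(R)\}$, together with Theorem
\ref{thm:unif}(ii) for the ring $R/\fz$.

Next, let $M' \subseteq M$ be finitely generated modules. By Theorem
\ref{thm:unif}(i), there is an integer $a \ge 1$ such that
\begin{equation}\label{eq:ar}
  I^{an}M \cap M' \subseteq I^nM'
\end{equation}
for all $I$ and all $n \ge 1$. If $M$ is good with constant $c$, then
\eqref{eq:ar} shows that $M'$ is good with constant $ac$.

Suppose instead that $M'$ and $M/M'$ are good with constants $c'$ and $c''$,
and let $wx \in I^{c''ac'n}M$. Since $M/M'$ is good, we can write $x = x' + y$
with $x' \in M'$ and $y \in I^{ac'n}M$. Then
\[
  wx' \in I^{ac'n}M \cap M' \subseteq I^{c'n}M',
\]
so $x' \in I^nM'$ and $x \in I^nM$. Hence $M$ is good. We have shown that good
modules are closed under submodules and extensions.

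A minimal primary decomposition of the zero ideal embeds $R$ in a finite direct
sum of modules $M$, each with a single associated prime $\fz \in \Ass(R)$. Such
a module has a finite filtration with factors
$(0 :_M \fz^{j+1})/(0 :_M \fz^j)$. These factors are torsion-free over $R/\fz$,
so they embed in finite free $R/\fz$-modules and are good. Therefore each $M$
is good, and so is $R$.
\end{proof}

\begin{thebibliography}{MMRS25}
\bibitem[And18]{And18} Y. Andr\'e, \emph{La conjecture du facteur direct},
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{127} (2018).
\bibitem[AS07]{AS07} M. Aschenbrenner and H. Schoutens, \emph{Lefschetz
extensions, tight closure and big Cohen--Macaulay algebras}, Israel J. Math.
\textbf{161} (2007).
\bibitem[Bou72]{Bou72} N. Bourbaki, \emph{Commutative algebra}, Chapters 1--7,
Hermann, 1972.
\bibitem[Bou83]{Bou83} N. Bourbaki, \emph{Alg\`ebre commutative}, Chapitres 8
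et 9, Masson, 1983.
\bibitem[ELS01]{ELS01} L. Ein, R. Lazarsfeld, and K. E. Smith, \emph{Uniform
bounds and symbolic powers on smooth varieties}, Invent. Math. \textbf{144}
(2001).
\bibitem[GMS19]{GMS19} E. Grifo, L. Ma, and K. Schwede, \emph{Symbolic power
containments in singular rings in positive characteristic}, arXiv:1911.06307.
\bibitem[HE71]{HE71} M. Hochster and J. A. Eagon, \emph{Cohen--Macaulay rings,
invariant theory, and the generic perfection of determinantal loci}, Amer. J.
Math. \textbf{93} (1971).
\bibitem[Hei01]{Hei01} R. C. Heitmann, \emph{Extensions of plus closure},
J. Algebra \textbf{238} (2001).
\bibitem[HH95]{HH95} M. Hochster and C. Huneke, \emph{Applications of the
existence of big Cohen--Macaulay algebras}, Adv. Math. \textbf{113} (1995).
\bibitem[HH02]{HH02} M. Hochster and C. Huneke, \emph{Comparison of symbolic
and ordinary powers of ideals}, Invent. Math. \textbf{147} (2002).
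\bibitem[HH09]{HH09} M. Hochster and C. Huneke, \emph{Quasilength, latent
regular sequences, and content of local cohomology}, J. Algebra \textbf{322}
(2009).
\bibitem[HJ27]{HJ27} M. Hochster and Z. Jiang, \emph{Quasilength and size of
ideals in regular rings}, in preparation; announced in \cite{Jia26}.
\bibitem[HKV09]{HKV09} C. Huneke, D. Katz, and J. Validashti, \emph{Uniform
equivalence of symbolic and adic topologies}, Illinois J. Math. \textbf{53}
(2009).
\bibitem[Hoc73]{Hoc73} M. Hochster, \emph{Contracted ideals from integral
extensions of regular rings}, Nagoya Math. J. \textbf{51} (1973).
\bibitem[Jia21]{Jia21} Z. Jiang, \emph{Closure operations in complete local
rings of mixed characteristic}, J. Algebra \textbf{580} (2021).
\bibitem[Jia26]{Jia26} Z. Jiang, \emph{Size and quasilength},
arXiv:2612.47833.
\bibitem[Kol99]{Kol99} J. Koll\'ar, \emph{Effective Nullstellensatz for
arbitrary ideals}, J. Eur. Math. Soc. \textbf{1} (1999).
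\bibitem[LP26]{LP26} H. Luo and T. Polstra, \emph{Uniform bounds of
$F$-signature and effective ideal containments}, arXiv:2611.25974.
\bibitem[Mat89]{Mat89} H. Matsumura, \emph{Commutative ring theory}, Cambridge
Univ. Press, 1989.
\bibitem[MMRS25]{MMRS25} L. Ma, P. M. McDonald, R. R.G., and K. Schwede,
\emph{The Brian\c{c}on--Skoda theorem for pseudo-rational and Du Bois
singularities and uniformity in excellent rings}, arXiv:2510.11540.
\bibitem[MS18]{MS18} L. Ma and K. Schwede, \emph{Perfectoid multiplier/test
ideals in regular rings and bounds on symbolic powers}, Invent. Math.
\textbf{214} (2018).
\bibitem[Mur21]{Mur21} T. Murayama, \emph{Uniform bounds on symbolic powers in
regular rings}, arXiv:2111.06049.
\bibitem[Pol24]{Pol24} T. Polstra, \emph{Strong $F$-regularity and the uniform
symbolic topology property}, arXiv:2411.01480.
\bibitem[Pop86]{Pop86} D. Popescu, \emph{General N\'eron desingularization and
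approximation}, Nagoya Math. J. \textbf{104} (1986).
\bibitem[PS73]{PS73} C. Peskine and L. Szpiro, \emph{Dimension projective finie
et cohomologie locale}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{42}
(1973).
\bibitem[Qui73]{Qui73} D. Quillen, \emph{Higher algebraic $K$-theory. I},
Lecture Notes in Math. \textbf{341}, Springer, 1973.
\bibitem[RG18]{RG18} R. R.G., \emph{Closure operations that induce big
Cohen--Macaulay algebras}, J. Pure Appl. Algebra \textbf{222} (2018).
\bibitem[Rob76]{Rob76} P. Roberts, \emph{Two applications of dualizing
complexes over local rings}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{9}
(1976).
\bibitem[Rob87]{Rob87} P. Roberts, \emph{Le th\'eor\`eme d'intersection},
C. R. Acad. Sci. Paris S\'er. I Math. \textbf{304} (1987).
\bibitem[Ser65]{Ser65} J.-P. Serre, \emph{Alg\`ebre locale. Multiplicit\'es},
Lecture Notes in Math. \textbf{11}, Springer, 1965.
\bibitem[SH06]{SH06} I. Swanson and C. Huneke, \emph{Integral closure of
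ideals, rings, and modules}, Cambridge Univ. Press, 2006.
\bibitem[Stacks]{Stacks} The Stacks project authors, \emph{The Stacks project},
\url{https://stacks.math.columbia.edu}.
\bibitem[Swa00]{Swa00} I. Swanson, \emph{Linear equivalence of ideal
topologies}, Math. Z. \textbf{234} (2000).
\end{thebibliography}
\end{document}
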